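\documentclass[12pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\Cay}{Cay}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\beg}{begin}
\DeclareMathOperator{\ennd}{end}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\HH}{\mathbb H}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{define}[theorem]{Definition}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}

\begin{document}

\title{$1$-Laplacian spectral gap and Kazhdan subgroups
of three-dimensional Poincar\'e duality groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\Gamma$ be a Poincar\'e duality group of dimension three, and let $H$ be
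an infinite finitely generated group. Consider the Hodge--Laplace operator
$\Delta_1$ on square-summable edge functions in a Cayley complex of $H$.

We prove that \emph{if $\Delta_1$ is invertible then $H$ does not embed into
$\Gamma$, even coarsely}. Consequently, $\Gamma$ has no infinite subgroup with
Kazhdan's property~(T), and $\Gamma$ is not the fundamental group of a compact
K\"ahler manifold. Neither residual finiteness nor finite presentability is
assumed, and geometrization is not used.
\end{abstract}

{\footnotesize
\noindent Keywords: Hodge Laplacian, spectral gap, Poincar\'e duality group,
property (T), K\"ahler group.

\tableofcontents
}

\section{Introduction}
\label{sec:intro}

Let $H$ be a group with a finite generating set $S$, and let $L\in\mathbb N$.
Start from the Cayley graph with vertex set $H$ and edge set $E=H\times S$. For
each vertex and each word of length $\le L$ representing the identity, attach a
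face along the loop that starts at this vertex and reads this word. Denote the
resulting $2$-complex by $\Cay_L(H)$. It need not be simply connected.

A \emph{$k$-chain}, or a \emph{$k$-cochain}, is a real function on $k$-cells.
Infinite supports are allowed. The boundary $\partial$ and the coboundary $d$
are transposed to each other and are bounded in $\ell^2$-norms. Put
$$
\Delta_0=\partial d\ \mbox{ on }\ell^2(H),\qquad
\Delta_1=d\partial+\partial d\ \mbox{ on }\ell^2(E).
$$

\begin{define}
The group $H$ has a \emph{$1$-Laplacian spectral gap} if
$0\notin\spec\Delta_1$ for some $S$ and $L$.
\end{define}

For an infinite finitely presented group, this combines three conditions:
non-amenability, vanishing of the first $\ell^2$-Betti number, and the coexact
spectral gap studied by Dubashinskiy \cite{Du}. Our principal examples come from
the following standard fact. Its proof, an ultralimit argument in the manner of
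\cite{Sh}, is recalled in the Appendix.

\begin{prop}
\label{prop:T}
Every discrete group with property \emph{(T)} has a $1$-Laplacian spectral gap.
\end{prop}

Now we turn to the ambient group. A group $\Gamma$ is a \emph{$PD_3$-group} if
the trivial module $\Z$ has a finite resolution by finitely generated projective
$\Z\Gamma$-modules, $H^3(\Gamma;\Z\Gamma)\cong\Z$, and $H^i(\Gamma;\Z\Gamma)=0$
for $i\ne3$. Fundamental groups of closed aspherical $3$-manifolds are of this
kind, and Wall's question is whether there are any others; see \cite{Wa}. To
allow torsion, we work in a somewhat larger class.

\begin{define}
\label{def:PD}
A finitely generated group $\Gamma$ \emph{has three-dimensional duality} if
\begin{enumerate}
\item $H_1(\Cay_L(\Gamma);\Z)=0$ for some $L$, that is, $\Gamma$ is of type
$FP_2$;
\item $\Q$ has a finite resolution by finitely generated projective
$\Q\Gamma$-modules;
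\item $H^i(\Gamma;\Q\Gamma)=0$ for $i\neq3$, while $H^3(\Gamma;\Q\Gamma)\cong\Q$
and $\Gamma$ acts on it by signs.
\end{enumerate}
\end{define}

Every $PD_3$-group has three-dimensional duality. So does every hyperbolic group
with boundary $S^2$; see Section~\ref{sec:examples}. We prove the following.

\begin{theorem}
\label{th:main}
Let $\Gamma$ have three-dimensional duality, and let $H$ be an infinite finitely
generated group with a $1$-Laplacian spectral gap. Then there is no coarse
embedding of $H$ into $\Gamma$.
\end{theorem}

\begin{cor}
\label{cor:main}
Let $\Gamma$ have three-dimensional duality; for instance, let $\Gamma$ be any
$PD_3$-group. Then:
\begin{enumerate}
\item every subgroup of $\Gamma$ with property \emph{(T)} is finite, and in
particular $\Gamma$ does not have property \emph{(T)};
\item $\Gamma$ is not the fundamental group of a compact K\"ahler manifold.
\end{enumerate}
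\end{cor}

For $3$-manifold groups, the first assertion is a theorem of Fujiwara \cite{Fu}.
Its proof relies on geometrization, as does Lott's proof that zero lies in the
spectrum of universal covers of closed $3$-manifolds \cite{Lo}. Dimca and Suciu
\cite{DS} used Fujiwara's theorem to answer a question of Goldman and Donaldson:
a K\"ahler group that is the fundamental group of a closed $3$-manifold is
finite. Further proofs appeared in \cite{Ko} and \cite{BMS}. The cohomological
part of these arguments applies to abstract $PD_3$-groups and shows that a
K\"ahler $PD_3$-group must have property~(T), an observation attributed to
Delzant. This left the question whether a $PD_3$-group can have property~(T).
The strongest earlier result known to us is due to Rudd.

\begin{theorem}[\cite{Ru}]
\label{th:Rudd}
A residually finite $PD_3$-group does not have property \emph{(T)}, and hence is
not K\"ahler.
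\end{theorem}

Rudd's proof uses the coboundary expansion of finite covers established by Bader
and Sauer \cite{BS}; see also \cite{KN}. Corollary~\ref{cor:main} removes the
residual finiteness assumption, and it also treats subgroups of infinite index,
which do not inherit the duality. Theorem~\ref{th:Rudd} is not used below.

Our argument grows out of the one in \cite{Du}, where a coexact spectral gap is
shown to force exponential growth unless the group is virtually cyclic. We take
two ingredients from that paper. First, approximation of $\Delta_1^{-1}$ by
polynomials in $\Delta_1$ fills a curve inside a tube around it, up to an error
exponentially small in $\ell^2$. (For band matrices, this way of proving decay
goes back to \cite{DMS}.) Second, a coordinate along the curve extends to the
tube and shows that the error cannot vanish.

In \cite{Du}, these two facts imply that the tube has large volume. We show that
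in dimension three they contradict each other. The reason is that $2$-chains now
have codimension one, so a real filling can be rounded to an integer one by
taking a level set. This device is classical in geometric measure theory
\cite{Fe}, and integrality in codimension one is also central to \cite{BS}. We
round twice. The first rounding shows that real linking numbers of infinite
lines are integers. This allows a second rounding, which cuts off the whole tail
of the filling.

The lines to be linked with a given geodesic are supplied by the next lemma.

\begin{lemma}[on escaping rays]
\label{lemma:rays}
Let $H$ be finitely generated and non-amenable, let $\gamma$ be a two-sided
infinite geodesic in its Cayley graph, and let $\lambda>0$. There are $C,\mu>0$
such that every $y\in H$ is the beginning of an infinite path
$y=y_0,y_1,y_2,\dots$ with
$$
\sum_{n\ge0}e^{-\lambda\dist(y_n,\gamma)}\le Ce^{-\mu\dist(y,\gamma)}.
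$$
\end{lemma}

Section~\ref{sec:motivation} illustrates the argument in hyperbolic space. In
Section~\ref{sec:geometry} we prove Lemma~\ref{lemma:rays} and show that a
geodesic does not bound in a tube. Section~\ref{sec:spectral} contains the proof
of Theorem~\ref{th:main}. Section~\ref{sec:examples} gives applications and
examples showing that the hypotheses are needed. The Appendix contains two
standard arguments and the deduction of Corollary~\ref{cor:main}.

\medskip

\noindent{\bf Some notation.} Groups carry word metrics. A map
$\iota\colon H\to\Gamma$ is a \emph{coarse embedding} if it is Lipschitz and for
every $r$ there is $r'$ such that $\dist(\iota x,\iota y)\le r$ implies
$\dist(x,y)\le r'$. The inclusion of a finitely generated subgroup is an example.
Distances between cells are measured between their initial vertices.

For a chain $f$ or a matrix $A$, we write $|f|$ or $|A|$ for the entrywise
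absolute value. Inequalities between chains are pointwise. We put
$\langle f,g\rangle=\sum_\sigma f(\sigma)g(\sigma)$ when the sum converges
absolutely.

If $\gamma=(x_j)_{j\in\Z}$ is an edge path, its $j$th \emph{step} $e_j$ is the
$1$-chain supported on the edge traversed, with $\partial e_j=x_{j+1}-x_j$. If
$x_j\to\infty$ as $j\to\pm\infty$, then $f_\gamma=\sum_je_j$ is an integer
$1$-chain and $\partial f_\gamma=0$. The letter $C$ denotes constants that may
change from line to line.

\section{Motivation: linking of lines in hyperbolic space}
\label{sec:motivation}

This section is informal and is not needed for the proofs.

Let $\gamma$ be the vertical axis in the upper half-space model of $\HH^3$, let
$\theta$ be the angle around it, and put $\alpha=d\theta/2\pi$. Take a geodesic
$\gamma'$, disjoint from $\gamma$, with endpoints
$a,b\in\mathbb C\setminus\{0\}$. Then
$$
\int_{\gamma'}\alpha\equiv\frac{\arg(b/a)}{2\pi}\pmod{\Z}.
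$$
Thus two infinite lines have a linking number that is usually not an integer.

Let $\alpha'$ be the angular form of $\gamma'$, and let $P'_t$, $t\in\R/\Z$, be
the half-planes bounded by $\gamma'$. The coarea formula gives
$$
\int_0^1dt\int_{P'_t}|\alpha|=\int_{\HH^3}|\alpha|\,|\alpha'|.
$$
If this quantity were finite, Stokes' formula on a typical $P'_t$ would identify
$\int_{\gamma'}\alpha$ with the intersection number of $P'_t$ and $\gamma$, which
is an integer. So the integral diverges. The divergence is borderline: at
distance $r$ from the origin both forms typically have size $e^{-r}$, while the
sphere of radius $r$ has area of order $e^{2r}$.

A spectral gap would provide a little more decay. All such linking numbers would
then be integers, and the angle function would take the same value at any two
points at infinity other than the ends of $\gamma$. This is impossible for a
function that winds around $\gamma$. We shall carry out this reasoning without a
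boundary at infinity.

\section{Geometry around a geodesic}
\label{sec:geometry}

\noindent{\bf Proof of Lemma \ref{lemma:rays}.}
Let $(Y_n)$ be the lazy simple random walk started at $y$. By Kesten's theorem
\cite{Ke}, its transition operator has norm $\vartheta<1$ on $\ell^2(H)$. Hence
$\mathbb P(Y_n=v)\le\vartheta^n$ for every $v$. A ball of radius $r$ has at most
$K^r$ vertices, where $K=2|S|+1$. Fix $a\in(0,1)$ with $K^a\vartheta<1$.

If $\dist(Y_n,\gamma)\le an$, then $Y_n$ is within $an$ of a vertex of $\gamma$
that lies within $2n$ of $y$. Since $\gamma$ is a geodesic, it has at most $4n+1$
such vertices. Therefore
$$
\mathbb E\,e^{-\lambda\dist(Y_n,\gamma)}
\le(4n+1)(K^a\vartheta)^n+e^{-\lambda an}\le Ce^{-cn},
$$
with $C,c>0$ independent of $y$. Put $r=\dist(y,\gamma)$. For $n\le r/2$ we have
$\dist(Y_n,\gamma)\ge r/2$. Thus, for a suitable $\mu>0$,
$$
\mathbb E\sum_{n\ge0}e^{-\lambda\dist(Y_n,\gamma)}
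\le(r/2+1)e^{-\lambda r/2}+Ce^{-cr/2}\le Ce^{-\mu r}.
$$
Choose a trajectory for which the sum does not exceed its expectation. It tends
to infinity, so deleting its idle steps leaves an infinite path with the required
bound. $\blacksquare$

\medskip

Let $\iota\colon H\to\Gamma$ be a coarse embedding. Let $Y=\Cay_L(H)$, and let
$X=\Cay_{L'}(\Gamma)$ satisfy $H_1(X;\Z)=0$. Extend $\iota$ to chains as follows.
Send each edge of $Y$ to a geodesic path between the images of its ends. The
boundary of a face of $Y$ then goes to a loop of bounded length. Up to
translation there are finitely many such loops, and each bounds a finite integer
$2$-chain. Fix these fillings and use their translates to define $\iota$ on
faces. Then $\partial\iota=\iota\partial$.

Call an operator between spaces of chains \emph{local} if its matrix entries are
bounded and vanish for all pairs of cells farther apart than some constant. The
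distance from a cell of $Y$ to a cell of $X$ is measured in $\Gamma$, after
applying $\iota$. The operators $d$, $\partial$ and $\iota$ are local.

The map $\iota$ has fibres of bounded size, so a local operator has boundedly
many non-zero entries in each row and column. It therefore acts on arbitrary
chains and is bounded in $\ell^2$. Locality is preserved by sums, products,
transposition $A\mapsto A^*$, and the operation $A\mapsto|A|$. For a product that
goes from $Y$ to $X$ and back, this uses the definition of a coarse embedding.

The next lemma is the tube argument of \cite[Section 4]{Du}, with a line in place
of a loop.

\begin{lemma}
\label{lemma:tube}
Let $\gamma=(x_j)_{j\in\Z}$ be a geodesic in $Y$. No non-zero multiple of
$\iota f_\gamma$ is the boundary of a $2$-chain supported in a bounded
neighborhood of $\iota(\gamma)$.
\end{lemma}

\noindent{\bf Proof.}
Let $P$ be a $2$-chain with such a support. Let $U$ be the set of vertices within
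distance $R$ of $\{\iota x_j\}_{j\in\Z}$. Take $R$ so large that $U$ contains all
vertices of the faces in $\supp P$ and of the paths $\iota e_j$. For $v\in U$,
choose $\varphi(v)\in\Z$ with $\dist(v,\iota x_{\varphi(v)})\le R$.

The function $\varphi$ has finite fibres. Since $\iota$ is a coarse embedding and
$\gamma$ is a geodesic, we have $|\varphi(\iota x_j)-j|\le C$, and
$|\varphi(v)-\varphi(v')|\le C$ for adjacent $v,v'\in U$. Let $\chi$ be the
indicator of $\{\varphi>0\}$. Put $\psi(e)=\chi(\ennd e)-\chi(\beg e)$ if both
ends of $e$ are in $U$, and $\psi(e)=0$ otherwise. Then $\psi$ is finitely
supported, and $d\psi$ vanishes on $\supp P$. Hence
$\langle\psi,\partial P\rangle=0$. On the other hand,
$$
\langle\psi,\iota f_\gamma\rangle
=\lim_{j\to+\infty}\bigl(\chi(\iota x_j)-\chi(\iota x_{-j})\bigr)=1.
\quad\blacksquare
$$

\section{Spectral filling and integer rounding}
\label{sec:spectral}

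Suppose that Theorem~\ref{th:main} fails. Thus $\Gamma$ has three-dimensional
duality, $H$ is infinite, $\Delta_1$ is invertible on $Y=\Cay_L(H)$, and
$\iota\colon H\to\Gamma$ is a coarse embedding. Choose $X$ and extend $\iota$ to
chains as in Section~\ref{sec:geometry}.

We first work in $Y$. Let $\spec\Delta_1\subset[\eps,M]$ with $0<\eps<M$. For
$v\in\ell^2(H)$,
$$
\|\Delta_0v\|^2=\langle\Delta_1dv,dv\rangle\ge\eps\langle\Delta_0v,v\rangle.
$$
So $\spec\Delta_0\subset\{0\}\cup[\eps,\infty)$. Since $H$ is infinite, zero is
not an eigenvalue. Hence $\Delta_0$ is invertible, and $H$ is non-amenable by
Kesten's theorem. From $\partial\Delta_1=\Delta_0\partial$ we also get
\begin{equation}
\label{eq:commute}
\partial\Delta_1^{-1}=\Delta_0^{-1}\partial.
\end{equation}

The polynomials $p_n(t)=M^{-1}\sum_{k<n}(1-t/M)^k$ satisfy
$$
\|\Delta_1^{-1}-p_n(\Delta_1)\|\le\eps^{-1}(1-\eps/M)^n.
$$
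If $e$ is an edge, regarded as a $1$-chain, then $p_n(\Delta_1)e$ is supported
within distance $Cn$ of $e$. Put $b_e=d\Delta_1^{-1}e$. It follows that there is
$\kappa>0$ such that, for all $e$ and all $r\ge0$,
\begin{equation}
\label{eq:decay}
\|\Delta_1^{-1}e\|_{\ell^2(\{\dist(\cdot,e)\ge r\})}
+\|b_e\|_{\ell^2(\{\dist(\cdot,e)\ge r\})}\le Ce^{-\kappa r}.
\end{equation}

\begin{lemma}[on filling]
\label{lemma:fill}
Let $\gamma=(x_j)_{j\in\Z}$ be a path in $Y$ with steps $e_j$, and suppose that
$\sum_je^{-\kappa\dist(1_H,x_j)}<\infty$. Then the series
$b_\gamma=\sum_jb_{e_j}$ converges absolutely at each face, and
$\partial b_\gamma=f_\gamma$.
\end{lemma}

\noindent{\bf Proof.}
By (\ref{eq:decay}), both this series and $g=\sum_j\Delta_1^{-1}e_j$ converge
absolutely at each cell. Local operators can be applied term by term, so
$b_\gamma=dg$ and $\Delta_1g=f_\gamma$. By (\ref{eq:commute}), the series for
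$\partial g$ telescopes:
$$
\partial g=\lim_{j\to+\infty}\Delta_0^{-1}(x_j-x_{-j})\quad\mbox{pointwise}.
$$
The vertices $x_{\pm j}$, regarded as unit vectors in $\ell^2(H)$, tend weakly to
zero. Thus $\partial g=0$, and $f_\gamma=\partial dg=\partial b_\gamma$.
$\blacksquare$

\medskip

From now on, fix a two-sided infinite geodesic $\gamma=(x_i)_{i\in\Z}$ in $Y$.
One exists because $H$ is infinite. Put
$$
\rho(y)=e^{-\kappa\dist(y,\gamma)/4}.
$$
A ball of radius $r$ contains at most $2r+1$ vertices of $\gamma$. Therefore
\begin{equation}
\label{eq:sum}
\sum_{i\in\Z}e^{-\kappa\dist(y,x_i)/2}\le C\rho(y).
\end{equation}
Call a path $\gamma'=(y_j)_{j\in\Z}$ \emph{escaping} if $\sum_j\rho(y_j)<\infty$.
Lemma~\ref{lemma:fill} applies to $\gamma$. It also applies to every escaping
path, since $\dist(y_j,\gamma)\le\dist(y_j,x_0)$.

\begin{lemma}
\label{lemma:overlap}
Let $\gamma'$ be escaping, and let $Q$ be a local operator on $2$-chains of $Y$
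with non-negative entries. Then
$\langle Q|b_\gamma|,|b_{\gamma'}|\rangle<\infty$.
\end{lemma}

\noindent{\bf Proof.}
Take edges $e,e'$ at distance $r$. Write $|b_e|=a_1+a_2$, where $a_1$ is the
restriction to the faces at distance $<r/2$ from $e$. By (\ref{eq:decay}),
$\|a_2\|\le Ce^{-\kappa r/2}$. The chain $Qa_1$ has bounded norm and is supported
at distance $\ge r/2-C$ from $e'$, where $b_{e'}$ has norm at most
$Ce^{-\kappa r/2}$. The Cauchy--Schwarz inequality gives
$$
\langle Q|b_e|,|b_{e'}|\rangle\le Ce^{-\kappa\dist(e,e')/2}.
$$
Sum over the steps $e$ of $\gamma$ and $e'$ of $\gamma'$. By (\ref{eq:sum}), the
total is at most $C\sum_j\rho(y_j)$. $\blacksquare$

\medskip

Now we pass to $X$. Duality enters only through the following operators, which
are constructed in the Appendix.

\begin{prop}
\label{prop:duality}
There are an integer $N\ge1$ and local operators on $X$ with integer entries,
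\begin{align*}
D&\colon\{k\mbox{-chains}\}\to\{(3-k)\mbox{-cochains}\},\quad k=1,2,\\
D'&\colon\{k\mbox{-cochains}\}\to\{(3-k)\mbox{-chains}\},\quad k=1,2,\\
T&\colon\{1\mbox{-chains}\}\to\{2\mbox{-chains}\},
\end{align*}
such that $dD=D\partial$ on $2$-chains, $\partial D'=D'd$ on $1$-cochains, and
$D'Df=Nf+\partial Tf$ for every $1$-chain $f$ with $\partial f=0$.
\end{prop}

For $s\in\R/\Z$, let $\{s\}$ be its representative in $[0,1)$.

\begin{lemma}[on rounding]
\label{lemma:round}
Let $B$ be a real $2$-chain in $X$ whose boundary $f=\partial B$ is
integer-valued, and put $\alpha=DB$. There is $u\colon\Gamma\to\R/\Z$ with
$du\equiv\alpha\pmod\Z$. For $t\in\R/\Z$, define
\begin{equation}
\label{eq:round}
\alpha_t(e)=\bigl\lfloor\{u(\beg e)-t\}+\alpha(e)\bigr\rfloor,\qquad
P_t=D'\alpha_t-Tf.
\end{equation}
Then every $P_t$ is an integer $2$-chain with $\partial P_t=Nf$. Moreover,
$$
\int_0^1|P_t|\,dt\le Q_0|B|,\qquad\mbox{where }
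Q_0=|D'|\,|D|+|T|\,|\partial|.
$$
\end{lemma}

\noindent{\bf Proof.}
The cochain $d\alpha=Df$ is integer-valued. As $H_1(X;\Z)=0$, the sum of $\alpha$
along every finite loop is an integer. This gives $u$.

The fractional part of $\{u(\beg e)-t\}+\alpha(e)$ is $\{u(\ennd e)-t\}$. Hence
$\alpha_t=\alpha-d\{u-t\}$, and $d\alpha_t=Df$. It follows that
$$
\partial P_t=D'Df-\partial Tf=Nf.
$$
For any $a\in\R$, the function $s\mapsto\lfloor s+a\rfloor$ on $[0,1)$ does not
change sign and has mean $a$. So $\int_0^1|\alpha_t|\,dt=|\alpha|$. Together with
$|\alpha|\le|D|\,|B|$ and $|f|\le|\partial|\,|B|$, this proves the last
assertion. $\blacksquare$

\medskip

Apply Lemma~\ref{lemma:round} to $B=N\iota b_\gamma$, and keep the letters
$\alpha$, $u$, $\alpha_t$, $P_t$ for the resulting objects. Thus
$$
\alpha=ND\iota b_\gamma,\qquad d\alpha=ND\iota f_\gamma,\qquad
\partial P_t=N^2\iota f_\gamma.
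$$
By (\ref{eq:decay}) and (\ref{eq:sum}), the value of $|b_\gamma|$ on a face with
initial vertex $y$ is at most $C\rho(y)$. The operator $D\iota$ is local, and
$\rho$ changes by a bounded factor along an edge of $Y$. Hence there is $R_0$
such that
\begin{equation}
\label{eq:support}
\alpha(e)=0\quad\mbox{if }\dist(e,\iota H)>R_0,
\end{equation}
and for every $R$ there is $C_R$ such that
\begin{equation}
\label{eq:small}
|\alpha(e)|\le C_R\,\rho(y)\quad\mbox{if }y\in H\mbox{ and }\dist(e,\iota y)\le R.
\end{equation}

\begin{lemma}[on linking numbers]
\label{lemma:link}
If $\gamma'=(y_j)_{j\in\Z}$ is escaping, then $u(\iota y_j)$ has limits in
$\R/\Z$ as $j\to+\infty$ and as $j\to-\infty$, and these limits coincide.
\end{lemma}

\noindent{\bf Proof.}
Let $e'_j$ be the steps of $\gamma'$. By the choice of $u$ and by
(\ref{eq:small}),
\begin{equation}
\label{eq:step}
u(\iota y_{j+1})-u(\iota y_j)\equiv\langle\alpha,\iota e'_j\rangle\pmod\Z,
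\qquad
\langle|\alpha|,|\iota e'_j|\rangle\le C\rho(y_j).
\end{equation}
So both limits exist, and their difference is
$\langle\alpha,\iota f_{\gamma'}\rangle$ modulo $\Z$. We have to show that this
number is an integer.

Apply Lemma~\ref{lemma:round} to the chain $\iota b_{\gamma'}$. We obtain integer
chains $P'_t$ with $\partial P'_t=N\iota f_{\gamma'}$. Consider the non-negative
function $w=|d|\,|\alpha|$ on the faces of $X$. By Tonelli's theorem,
$$
\int_0^1\langle w,|P'_t|\rangle\,dt
\le\bigl\langle N|d|\,|D|\,|\iota|\,|b_\gamma|,\;Q_0|\iota|\,|b_{\gamma'}|\bigr\rangle
=\langle Q|b_\gamma|,|b_{\gamma'}|\rangle,
$$
where $Q=N|\iota|^*Q_0^*|d|\,|D|\,|\iota|$ is local on $Y$. The right-hand side
is finite by Lemma~\ref{lemma:overlap}. Fix $t$ with
$\langle w,|P'_t|\rangle<\infty$.

This inequality says that the double series
$\sum_{\sigma,e}P'_t(\sigma)\,[\sigma:e]\,\alpha(e)$ converges absolutely; here
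$[\sigma:e]$ is the coefficient of $e$ in $\partial\sigma$. Summing it in the two
possible orders gives
$$
N\langle\alpha,\iota f_{\gamma'}\rangle
=\langle\alpha,\partial P'_t\rangle
=\langle d\alpha,P'_t\rangle
=N\langle D\iota f_\gamma,P'_t\rangle.
$$
The last pairing is an absolutely convergent sum of integers, so it is an
integer. $\blacksquare$

\medskip

\noindent{\bf Proof of Theorem \ref{th:main}.}
For each $y\in H$, choose a ray as in Lemma~\ref{lemma:rays}, with
$\lambda=\kappa/4$. Any two of these rays, joined by a finite path between their
initial vertices, form an escaping path. By Lemma~\ref{lemma:link}, the function
$u\circ\iota$ has one and the same limit $u_\infty$ along all the chosen rays.
Summing (\ref{eq:step}) along the ray from $y$, we get
\begin{equation}
\label{eq:limit}
\dist_{\R/\Z}\bigl(u(\iota y),u_\infty\bigr)\le Ce^{-\mu\dist(y,\gamma)}.
\end{equation}

Put $t=u_\infty+1/2$. We claim that $\alpha_t(e)=0$ for every edge $e$ far enough
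from $\iota(\gamma)$. If $\alpha(e)=0$, this is immediate from (\ref{eq:round}).
Otherwise, (\ref{eq:support}) gives $y\in H$ with $\dist(e,\iota y)\le R_0$. Join
$\iota y$ to $\beg e$ by a path of length $\le R_0$, and use (\ref{eq:small}) on
its edges and on $e$. Together with (\ref{eq:limit}), this yields
$$
\dist_{\R/\Z}\bigl(u(\beg e),u_\infty\bigr)+|\alpha(e)|
\le Ce^{-\mu\dist(y,\gamma)}+C\rho(y).
$$
Since $\iota$ is Lipschitz, $\dist(y,\gamma)$ is large when $e$ is far from
$\iota(\gamma)$. The right-hand side is then less than $1/4$. So
$\{u(\beg e)-t\}+\alpha(e)$ lies in $(1/4,3/4)$, and its integer part is zero.
This proves the claim.

The operators $D'$ and $T$ are local. Therefore
$P_t=D'\alpha_t-NT\iota f_\gamma$ is supported in a bounded neighborhood of
$\iota(\gamma)$. But $\partial P_t=N^2\iota f_\gamma$, contrary to
Lemma~\ref{lemma:tube}. $\blacksquare$

\section{Examples}
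\label{sec:examples}

\subsection{Closed $3$-manifolds}

Let $M$ be a closed orientable $3$-manifold. By the prime decomposition and the
sphere theorem, $\pi_1M$ is a free product of finite groups, infinite cyclic
groups and $PD_3$-groups. A group with property~(T) acting on a tree without
inversions fixes a vertex \cite{BHV}. So any subgroup of $\pi_1M$ with
property~(T) is conjugate into a factor, and it is finite by
Corollary~\ref{cor:main}. This recovers Fujiwara's theorem for such manifolds
without geometrization or any of its consequences.

\subsection{Hyperbolic groups with sphere or carpet boundary}

\begin{prop}
Let $G$ be a hyperbolic group whose boundary is homeomorphic to $S^2$ or to the
Sierpi\'nski carpet. Then no infinite group with property \emph{(T)} embeds
coarsely into $G$.
\end{prop}

\noindent{\bf Proof.}
A hyperbolic group is finitely presented. It acts properly and cocompactly on a
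contractible Rips complex, whose rational chain complex is a resolution as in
Definition~\ref{def:PD}. By Bestvina and Mess \cite{BM}, $H^i(G;\Z G)$ is the
reduced \v Cech cohomology of the boundary in degree $i-1$. Also
$H^i(G;\Q G)=H^i(G;\Z G)\otimes\Q$. Thus $G$ has three-dimensional duality if its
boundary is $S^2$.

If the boundary is a carpet, then $G$ is a subgroup of a hyperbolic group with
boundary $S^2$, namely its double along the peripheral subgroups \cite{KK}. In
both cases, apply Proposition~\ref{prop:T} and Theorem~\ref{th:main}.
$\blacksquare$

\subsection{Surface groups and their products}

Let $\Sigma$ be a closed orientable surface of genus $\ge2$. Its fundamental
group has a coexact $1$-Laplacian spectral gap \cite[Section 5.2]{Du} and is a
subgroup of the $PD_3$-group $\pi_1(\Sigma\times S^1)$. So the coexact gap alone
is not enough in Theorem~\ref{th:main}.

The theorem also fails in dimension four. Give $\Sigma\times\Sigma$ the product
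of the standard one-vertex cell structures. On the universal cover, its
$1$-Laplacian is
$$
(\Delta_1\otimes1+1\otimes\Delta_0)\oplus(\Delta_0\otimes1+1\otimes\Delta_1),
$$
where $\Delta_0$ and $\Delta_1$ are the Laplacians of the universal cover of
$\Sigma$. This operator is invertible because $\pi_1\Sigma$ is non-amenable.
Attaching more faces only increases it. Hence the four-dimensional Poincar\'e
duality group $\pi_1(\Sigma\times\Sigma)$ itself has a $1$-Laplacian spectral
gap.

\section{Appendix: remaining proofs}
\label{sec:appendix}

\noindent{\bf Proof of Proposition \ref{prop:T}.}
A discrete group $H$ with property~(T) is finitely generated, and each of its
$1$-cocycles with values in a unitary representation is a coboundary \cite{BHV}.
Fix a finite generating set $S$, and let $\pi$ be the right regular
representation.

An element $f\in\ell^2(E)=\ell^2(H)^S$ determines a cocycle $c$ of the free group
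on $S$ by
$$
c(s)=f(\cdot,s),\qquad c(gg')=c(g)+\pi(g)c(g').
$$
On the faces labelled by a word $r$, the cochain $df$ equals $c(r)$. Also
$\partial f=\sum_{s\in S}(\pi(s)^{-1}-1)c(s)$.

Suppose that there is no gap for any $L$. Then there are unit vectors
$f_L\in\ell^2(E)$ with $\|\partial f_L\|^2+\|df_L\|^2<1/L$, where $d$ is taken in
$\Cay_L(H)$. Pass to a Hilbert space ultrapower $\tilde\pi$ of $\pi$. The
corresponding cocycles define a cocycle $\tilde c$ that vanishes on every
relation, and so descends to $H$. It satisfies
$$
\sum_{s\in S}\|\tilde c(s)\|^2=1,\qquad
\sum_{s\in S}(\tilde\pi(s)^{-1}-1)\tilde c(s)=0.
$$
By property~(T), $\tilde c(s)=\tilde\pi(s)v-v$ for some $v$. Pairing the second
identity with $v$ gives $\sum_s\|\tilde c(s)\|^2=0$, a contradiction.
$\blacksquare$

\medskip

\noindent{\bf Proof of Proposition \ref{prop:duality}.}
For $k=0,1,2$, let $C_k$ be the module of finitely supported rational $k$-chains
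of $X$. These are finitely generated free $\Q\Gamma$-modules, and
$C_2\to C_1\to C_0\to\Q\to0$ is exact. By conditions 2 and 3 of
Definition~\ref{def:PD}, the module $\Q$ has projective dimension three. By
Schanuel's lemma, $C_3=\ker(C_2\to C_1)$ is finitely generated and projective;
see \cite[Chapter VIII]{Br}. Thus $C_*$ is a projective resolution of $\Q$.

Put $C^k=\Hom_{\Q\Gamma}(C_k,\Q\Gamma)$, regarded as a left module. For $k\le2$,
this is the module of finitely supported rational cochains, with differential
$d$. By condition 3, the sequence
$$
0\to C^0\to C^1\to C^2\to C^3\to H^3(\Gamma;\Q\Gamma)\to0
$$
is exact. Twist the action on it by the sign character from that condition. It
then becomes another projective resolution of the trivial module $\Q$.

Any two projective resolutions are chain homotopy equivalent. So there are
equivariant chain maps $D\colon C_k\to C^{3-k}$ and $D'\colon C^{3-k}\to C_k$,
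and an equivariant homotopy $T$ with
$$
D'D=1+\partial T+T\partial.
$$
In the degrees that occur in the Proposition, and for $T\colon C_0\to C_1$, these
are maps between finitely generated free modules. They commute with translations
up to sign. Hence they are local, and their entries have a common denominator
$m$. Replace $D,D',T$ by $mD,mD',m^2T$, and put $N=m^2$. By locality, the
identities extend from finitely supported rational chains to all real chains.
$\blacksquare$

\medskip

\noindent{\bf Proof of Corollary \ref{cor:main}.}
The assertion about subgroups follows from Proposition~\ref{prop:T} and
Theorem~\ref{th:main}. The group $\Gamma$ is infinite because
$H^0(\Gamma;\Q\Gamma)=0$, so it does not have property~(T).

The second assertion follows by the known reduction mentioned in the
Introduction, which we recall. Suppose that $\Gamma=\pi_1M$, where $(M,\omega)$
is a compact K\"ahler manifold of complex dimension $n$. After passing to a cover
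of degree at most two, we may assume that $\Gamma$ acts trivially on
$H^3(\Gamma;\Q\Gamma)$. Then the cup product
$$
H^2(\Gamma;\R)\times H^1(\Gamma;\R)\to H^3(\Gamma;\R)\cong\R
$$
is a perfect pairing. By a theorem of Reznikov \cite{Re}, a K\"ahler group
without property~(T) has non-zero second real cohomology. Hence
$H^1(M;\R)=H^1(\Gamma;\R)\ne0$.

Pull classes in $H^2(\Gamma;\R)$ back to $M$. The functional
$\beta\mapsto\int_M\beta\wedge\omega^{n-1}$ is then the cup product with some
$c\in H^1(\Gamma;\R)$. By the hard Lefschetz theorem, the form
$(a,b)\mapsto a\cup b\cup c$ on $H^1(\Gamma;\R)$ is non-degenerate. In
particular, $c\neq0$. But $c\cup b\cup c=0$ for every $b$, so the form is
degenerate. This contradiction completes the proof. $\blacksquare$

\end{document}
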